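\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\be}{\boldsymbol\epsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}
\title{Inelasticity of All Two-Wave Collisions for a Boussinesq type Equation in a Magneto-Electro-Elastic Circular Rod}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Longitudinal waves in a magneto-electro-elastic circular rod obey the improved Boussinesq equation. We prove that every collision of two of its solitary waves is inelastic. For any two distinct velocities there is, up to translations, exactly one solution made of these two waves in the remote past. It never separates into a finite sum of solitary waves with distinct velocities in the future. Head-on and overtaking collisions of all amplitudes are covered, and no rate of convergence is assumed. The obstruction is the logarithmic term that appears in the Painlev\'e test.
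\end{abstract}
\textbf{PACS Nos 02.30.Ik; 02.30.Jr; 05.45.Yv}

\section{Introduction:}
Many nonlinear wave equations have solitary waves. In integrable equations two such waves pass through each other and leave nothing behind. Failure of the Painlev\'e test [1] is usually taken as a sign that this property is lost. The test concerns complex singularities, however, and by itself says nothing about real collisions.

In this work we settle the collision problem for the equation of Xue, Pan and Zhang [2] for a magneto-electro-elastic (MEE) circular rod,
\begin{equation}
u_{tt}-v_0^2u_{xx}-\Big(\frac{v_0^2}{2}u^2+mu_{tt}\Big)_{xx}=0,\qquad v_0,m>0. \label{rod}
\end{equation}
Ghosh, Maitra and Roy Chowdhury [3] obtained its single solitary waves and Lie point symmetries, and used a Painlev\'e test to argue that it is not integrable.

Scaling $x$ and $t$ gives $v_0=m=1$, the improved Boussinesq equation. With $K=(1-\partial_x^2)^{-1}$ and $\bu=(u,v)$ we write it as
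\begin{equation}
\bu_t=\cF(\bu):=\big(v_x,\;K(u+u^2/2)_x\big). \label{sys}
\end{equation}
This is an ordinary differential equation in $Y=H^1\times H^2$. We also use $X=L^2\times H^1$. The solitary waves are $\bQ_c(x-ct)$, $|c|>1$, where
\[
\bQ_c=(Q_c,-cQ_c),\qquad Q_c(y)=3c^2\kappa^2\sech^2(\kappa y/2),\qquad \kappa=\sqrt{1-c^{-2}} .
\]
We call a solution an \emph{$N$-wave at $+\infty$} ($N\ge0$) if there are distinct velocities $c_1,\dots,c_N$ and $C^1$ functions $\xi_j$ with $\xi_j'\to c_j$ such that
\[
\Big\|\bu(t)-\sum_{j}\bQ_{c_j}(\cdot-\xi_j(t))\Big\|_Y\to0\qquad(t\to+\infty).
\]
An $N$-wave at $-\infty$ is defined in the same way.

\begin{theorem}
Let $c_1\neq c_2$ and $|c_1|,|c_2|>1$.
\begin{enumerate}
\item[(a)] There is a $2$-wave at $-\infty$ with velocities $c_1,c_2$. It is unique up to translations of $x$ and $t$.
\item[(b)] This solution is not an $N$-wave at $+\infty$, for any $N$ and any outgoing velocities.
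\end{enumerate}
\end{theorem}

Inelastic collisions for this equation were observed numerically by Bogolubsky [4]. Clarkson, LeVeque and Saxton [5] studied related rod equations by the Painlev\'e test, numerics and formal asymptotics. We know of no earlier proof for \eqref{rod} at any pair of speeds.

The closest rigorous results concern one-way equations. For the BBM equation, inelasticity is known for waves of very different or nearly equal sizes [6,7]. For the quartic KdV equation, Martel and Merle [8] treated an explicit range of speeds, and Liu and Yang [9] treated every speed ratio. The idea of finding a contradiction in the exponential tail of the solution is from [8]. Part (a) is the analogue of a theorem of Martel [10]. We also use the exponential weights of Pego and Weinstein [11] and the local energy identity of Maul\'en and Mu\~noz [12]. Head-on collisions need a further argument, because the decisive term can lie behind arbitrarily many larger terms of the tail.

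Section 2 gives the Painlev\'e test, and section 3 turns its failure into a statement about scattering. Section 4 contains the linear estimates. Section 5 gives the rate of convergence and the outgoing velocities. Parts (a) and (b) are proved in sections 6 and 7, and section 8 concludes.

We use freely the symmetries $\bu\mapsto(u,-v)(-x,t)$ and $\bu\mapsto\bu(-x,-t)$. Throughout, $\theta$ is a smooth step function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Positive constants $C,\delta,\varepsilon$ may change from line to line.

\section{Painlev\'e Test:}
The travelling wave reduction tested in [3] integrates twice to the Weierstrass equation or the first Painlev\'e equation. It therefore does have the Painlev\'e property, and the test has to be applied to the full equation.

Put $u=\sum_{n\ge0}u_n(t)(x-\xi(t))^{n-2}$ with $\xi'\ne0$. The two leading orders give
\[
u_0=-12\xi'^2,\qquad u_1=-12\xi''.
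\]
Since $u_{tt}$ is a second $x$-derivative, the residues of $u$ and $xu$ at the pole must be affine in $t$. These residues are $-12\xi''$ and $-6(\xi^2)''$. Hence $\xi$ and $\xi^2$ are polynomials of degree at most three, so $\xi$ is affine. A pole cannot accelerate, and the equation fails the test. We next use the linearized form of this obstruction.

\section{Scattering by a Solitary Wave:}
Let $c>1$, $y=x-ct$, $a=\lambda/c\neq0$ and $b(y)=\frac{\kappa^2}{2}\sech^2(\kappa y/2)$. A perturbation $e^{\lambda t}w(y)$ of $Q_c$ satisfies
\begin{equation}
D(\partial)w+(6bw)''=0,\qquad D(\mu)=(\mu-a)^2(\mu^2-1)+c^{-2}\mu^2. \label{lin}
\end{equation}
Equivalently, $w=\phi''$ for a unique solution $\phi$ of
\begin{equation}
(\partial-a)^2(\phi-\phi'')=W\phi'',\qquad W=1-\kappa^2+6b. \label{phi}
\end{equation}
Equation \eqref{phi} and its derivative express $\phi$ through $w$ and derivatives of $w$.

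\emph{Roots of $D$.} In the strip $|\re\mu|<1$ the roots solve $\lambda=c\mu\pm\Omega(\mu)$, where $\Omega(\mu)=\mu/\sqrt{1-\mu^2}$. Integrating $\Omega'=(1-\mu^2)^{-3/2}$ horizontally from the imaginary axis gives
\begin{equation}
|\re\Omega(\mu)|\le\Omega(|\re\mu|). \label{Om}
\end{equation}
Also $\Omega(s)<cs$ for $0<s<\kappa$, and $\Omega(\kappa)=c\kappa$. This has two consequences.
\begin{itemize}
\item If $\re\lambda>0$, no root has $-\kappa\le\re\mu\le0$. Letting $\lambda\to+\infty$ shows that exactly one root, $\mu_-$, lies to the left of this strip. It is real if $\lambda$ is real.
\item If $a=i\tau$ with $\tau>0$, there are two simple imaginary roots $ik_\pm$, where $k_\pm$ solves $k\pm k/(c\sqrt{1+k^2})=\tau$. The others are $\mu_-$ and $-\bar\mu_-$, with $\re\mu_-\le-\kappa$. The roots add up to $2a$ and $k_++k_->2\tau$, so $\im\mu_-<0$.
\end{itemize}

\emph{Singular points.} In the variable $e^{\kappa y}$, equation \eqref{lin} has only the regular singular points $0,-1,\infty$. So at $\pm\infty$ every solution has a convergent Frobenius expansion in terms $y^je^{\mu y}$.

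For $y=i\pi/\kappa+s$ we have $6b=-3\kappa^2/\sinh^2(\kappa s/2)$, and the exponents at $s=0$ are $-3,2,3,4$. Thus $\rho(w)=\lim_{s\to0}s^3w$ exists and is the same on all local branches. If $\rho(w)=0$, then $w=O(s^2)$.

If $w$ is single valued near $s=0$, then $\phi=\frac12\rho(w)s^{-1}+\cdots$ is a Laurent series. The coefficient of $s^{-4}$ in \eqref{phi} gives $a\rho(w)=0$. Hence
\begin{equation}
w\text{ single valued near }i\pi/\kappa\quad\Longrightarrow\quad w=O(s^2). \label{pain}
\end{equation}

\begin{lemma}\label{scat}
Let $\lambda>0$ and let $\mu_0>0$ be a root of $D$. Assume that no two distinct roots with positive real part differ by an integer multiple of $\kappa$. Let $w$ solve \eqref{lin} and be bounded at $-\infty$. Suppose that, among the terms $y^je^{\mu y}$ with $D(\mu)=0$ and $\re\mu>0$, at most $e^{\mu_0y}$ occurs in the expansions of $w$ at $\pm\infty$. Then $w=0$.
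\end{lemma}
\begin{proof}
Let $w_-$ be the Frobenius solution asymptotic to $e^{\mu_-y}$ at $+\infty$. The hypotheses give
\[
w=e^{\mu_0y}f_-(e^{\kappa y})\quad(\re y<0),\qquad
w=e^{\mu_0y}f_+(e^{-\kappa y})+(\gamma_1+\gamma_2y)w_-\quad(\re y>0).
\]
Here $f_\pm$ are holomorphic in the unit disc, and $\gamma_2=0$ unless $\mu_0-\mu_-\in\kappa\mathbb Z$.

The shift $y\mapsto y+2\pi i/\kappa$ multiplies $w$ by $e^{2\pi i\mu_0/\kappa}$ on the left. It does the same on the right, up to a multiple of $w_-$. So the continuations of $w$ passing to the left and to the right of $i\pi/\kappa$ differ by $\gamma w_-$ for some constant $\gamma$.

Suppose $\gamma\ne0$. Then $\rho(w_-)=0$, so $6bw_-$ stays bounded as $s\downarrow0$. Up to a nonzero constant, $6bw_-=\sum_{n\ge1}h_ne^{\nu_ns}$ for $s>0$, with $\nu_n=\mu_--n\kappa$ and $h_1=1$. With $h_0=0$, equation \eqref{lin} gives
\[
h_{n+1}-2h_n+h_{n-1}=\frac{12\kappa^2\nu_n^2}{D(\nu_n)}\,h_n\qquad(n\ge1).
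\]
Since $D(\nu_n)>0$, we get $h_n\ge n$. The sum is then unbounded as $s\downarrow0$, a contradiction.

Therefore $\gamma=0$, and $e^{-\mu_0y}w$ is single valued with period $2\pi i/\kappa$. By \eqref{pain} it is entire and vanishes at $i\pi/\kappa$. It is also bounded, so it is zero.
\end{proof}

\section{Linear Estimates:}
\begin{lemma}\label{imag}
Let $a=i\tau$, $\tau>0$. The solution $\phi$ of \eqref{phi} asymptotic to $e^{\mu_-y}$ at $+\infty$ is unbounded at $-\infty$.
\end{lemma}
\begin{proof}
Put $\dd=\partial-a$, $\psi=\phi'$, $w=\psi'$, $\chi=\dd\phi$ and $P=\chi-\chi''$. Then
\[
\dd\psi=\chi',\qquad \dd w=\chi''=\chi-P,\qquad \dd P=Ww.
\]
Write $\ip fg=\re(\bar fg)$. The product rule for $\ip fg'$ holds with either $\partial$ or $\dd$.

\emph{Step 1: three identities.} The function $\im(\bar Pw-\bar\chi\chi')$ is constant and vanishes at $+\infty$. So
\begin{equation}
\im(\bar w\chi'')+\tau\ip\psi\chi=0. \label{i1}
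\end{equation}
The difference of the two sides of the next inequality has derivative $-W'|P|^2/W^2$ and vanishes at $+\infty$. Hence
\begin{equation}
|P|^2/W+|w|^2+|\psi|^2<2\ip\psi\chi\qquad(y\ge0). \label{i2}
\end{equation}
Finally, $P(y)w(-y)+w(y)P(-y)-\chi(y)\chi'(-y)-\chi'(y)\chi(-y)$ is constant. If $\phi$ is bounded at $-\infty$, the constant is zero, which means
\begin{equation}
w\chi''=a\psi\chi\qquad\text{at }y=0. \label{i3}
\end{equation}

\emph{Step 2: two inequalities at $y=0$.} Let $r=\kappa\tanh(\kappa y/2)$, so that $r'=b$, $b'=-rb$ and $r^2=\kappa^2-2b$. Put $F=1-\kappa^2+3b=1+b-r^2$ and
\[
f=a\phi,\qquad j=a\psi,\qquad g=w+r\psi,\qquad h=g-j,\qquad n=P-F\psi .
\]
Then $\ip\psi j=0$ and
\begin{gather*}
\psi'=g-r\psi,\qquad \dd\psi=h-r\psi,\qquad f'=j,\qquad \dd j=ah-rj,\\
h'=rg-f-n,\qquad \dd g=rh-f-n,\qquad \dd n=3bg+Fj .
\end{gather*}
For a constant $\sigma>0$ put $V=F+3\sigma b$, $\nu=n/V$ and $\ell=g-\sigma j+r\nu$. Then $\dd\nu=j+\frac{3b}{V}(\ell+\sigma r\nu)$. Define
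\begin{gather*}
H_1=\ip{\psi}{r(n+f)+(b-r^2)g}+\tfrac r2\big(|g|^2+V|\nu|^2\big),\\
H_2=\tfrac12rb|f|^2-b\ip fh,\qquad H_3=\tfrac14b\ip\nu j .
\end{gather*}
These vanish at $+\infty$. The relations above give
\begin{align*}
H_1'/b&=\tfrac32|\ell|^2+(3\sigma-1)\ip gj-\tfrac32\sigma^2|j|^2+\tfrac12(V+3\sigma r^2)|\nu|^2,\\
H_2'/b&=|j|^2-\ip gj+\tfrac12(1+F)|f|^2+V\ip f\nu,\\
4H_3'/b&=|j|^2+\tfrac{3b}{V}\ip{\ell+\sigma r\nu}{j}-2r\ip\nu j+\ip{\nu}{ah}.
\end{align*}

Take $\sigma=2/3$. Then $V\le1+F$, so $(H_1+H_2)'/b\ge\frac13|j|^2+\frac V2|f+\nu|^2$. At $y=0$ we have $H_1+H_2=b\ip{\chi}{\chi'}$. Hence
\begin{equation}
\ip{\chi}{\chi'}<0\qquad\text{at }y=0. \label{a}
\end{equation}

Now take $\sigma=1/6$ and $\tau\le3/8$. Substituting $g=\ell+\frac16j-r\nu$ gives
\begin{align*}
\frac{(H_1+H_3)'}{b}={}&\tfrac32|\ell|^2+\tfrac18|j|^2+\big(\tfrac V2+\tfrac{r^2}4\big)|\nu|^2\\
&+\big(\tfrac{3b}{4V}-\tfrac12\big)\ip\ell j+\tfrac{rb}{8V}\ip\nu j+\tfrac14\ip{\nu}{a(\ell-\tfrac56j)}.
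\end{align*}
Since $V\ge\max(3b,1-r^2)$, this is at least
\[
\tfrac32|\ell|^2+\tfrac18|j|^2+\tfrac14|\nu|^2-\tfrac12|\ell||j|-\tfrac18|\nu||j|-\tfrac18|\nu||\ell|\;\ge\;\tfrac1{32}|j|^2 .
\]
Hence
\begin{equation}
\ip\psi w+\frac{1}{4V}\ip{P}{a\psi}<0\qquad\text{at }y=0,\text{ if }\tau\le3/8. \label{b}
\end{equation}

\emph{Step 3: the phase of $\psi$.} By \eqref{i2}, $\psi\ne0$ for $y\ge0$. Write, with real quantities,
\[
w/\psi=-\beta+ik,\qquad \chi''/\psi=\eta+i\zeta,\qquad \chi/\psi=\chi_1+i\chi_2 .
\]
Then $k'=\zeta-(\tau-2k)\beta$. Relations \eqref{i1} and \eqref{i2} give
\[
\beta\zeta+k\eta=\tau\chi_1,\qquad 2\chi_1>1+\beta^2+k^2+(\chi_1-\eta)^2/W .
\]
For $k<\tau$, completing the square in $\chi_1-\eta$ yields
\[
2\beta\zeta=2(\tau-k)\chi_1+2k(\chi_1-\eta)>(\tau-k)(1+\beta^2+k^2)-\frac{Wk^2}{\tau-k}.
\]
We have $W<3$. The product $(1+k^2)(\tau-k)^2$ is at least $4k^2$ for $0\le k\le\tau/3$, and at least $8\tau k^2$ for $k<0$. Therefore
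\begin{equation}
2\beta\zeta>(\tau-k)\beta^2\qquad\text{if }0\le k\le\tau/3,\text{ or if }k<0\text{ and }\tau\ge3/8. \label{key}
\end{equation}
In particular $\beta k'>0$ wherever $k=\tau/3$.

At $y=0$, inequalities \eqref{a} and \eqref{b} read
\begin{equation}
\beta\chi_1+(\tau-k)\chi_2>0,\qquad \tau(\chi_2-\zeta)<4V\beta . \label{ab}
\end{equation}
So if $\tau\le3/8$ and $k(0)<\tau$, at least one of $\beta(0)$, $\zeta(0)$ is positive.

We claim that $k<\tau/3$ on $[0,\infty]$. At $+\infty$ we have $\beta>0$ and $k<0$. Let $\tau\ge3/8$ and let $y$ decrease. By \eqref{key}, $\beta$ cannot vanish while $k\le\tau/3$. Then $k$ cannot reach $\tau/3$, because $k'>0$ there.

Now $k$ is continuous in $(y,\tau)\in[0,\infty]\times(0,\infty)$. If the claim fails, there is some $\tau<3/8$ with $\max k=\tau/3$. Since $\beta k'>0$ at the maximum, it is attained at $y=0$ with $k'<0$. Thus $\beta(0)<0$, and $\zeta(0)<0$ by \eqref{key}. We have just excluded this.

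\emph{Step 4.} Suppose that \eqref{i3} holds. Together with \eqref{i1} it gives, at $y=0$,
\[
\beta\zeta=0,\qquad k\eta=\tau\chi_1>0,\qquad \tau\chi_2=\beta\eta+k\zeta .
\]
By \eqref{key} and Step 3, $k<0$ and $\tau<3/8$. So $\eta<0$, one of $\beta,\zeta$ is positive and the other is zero. Then
\[
\tau\big[\beta\chi_1+(\tau-k)\chi_2\big]=\tau\beta\eta+(\tau-k)k\zeta<0,
\]
which contradicts \eqref{ab}.
\end{proof}

Let $A=c\partial_y+\cF'(\bQ_c)$, and let $X_\alpha$ have the norm $\|e^{\alpha y}\bu\|_X$. We quote one published result. Pego and Weinstein [11] proved that, for $c-1>0$ small, the linearized equation has no eigenvalue with $\re\lambda>0$ in the weighted space. By the position of the roots of $D$, such eigenvalues do not depend on $\alpha\in[0,\kappa)$.

\begin{lemma}\label{semi}
Let $c>1$ and $0<\alpha<\kappa$. In $X_\alpha$, zero is an isolated eigenvalue of $A$, with generalized eigenspace spanned by $\bQ_c'$ and $\partial_c\bQ_c$. On the spectral complement, $e^{tA}$ decays exponentially as $t\to+\infty$. In $X$ we have $\|e^{tA}\|\le C_\varepsilon e^{\varepsilon t}$ for all $t\ge0$ and $\varepsilon>0$.
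\end{lemma}
\begin{proof}
Write $A=A_0+BQ_c$ with $B(u,v)=(0,Ku_y)$, and let $\hat u(\mu)=\int e^{-\mu y}u\,dy$. For $0\le\alpha<\kappa$, give $X_\alpha$ the equivalent squared norm $\int_{\re\mu=-\alpha}(|\hat u|^2+|1-\mu^2||\hat v|^2)|d\mu|$. Then $A_0$ is normal, with spectrum $c\mu\pm\Omega(\mu)$.

Let $S$ be multiplication by $\sqrt{Q_c}$. Modulo compact operators, $S^*=S$, and both $S$ and $\exp(L\int_0^yQ_c)$ commute with $B$ and $\cF'(0)$. Indeed, the differences are of lower order and have decaying coefficients. Conjugation by $\exp(L\int_0^yQ_c)$ thus turns $A$ into
\[
A_0+S^*(B-cL)S+\text{compact}.
\]
The middle term is dissipative for large $L$. By \eqref{Om}, the essential growth bound of $e^{tA}$ is at most $\Omega(\alpha)-c\alpha$. This is negative for $\alpha>0$ and zero for $\alpha=0$.

Let $\alpha>0$. If $A(w,v)=(f_1,f_2)$, then
\[
\big(c^2(1-\partial^2)-1-Q_c\big)w=(1-\partial^2)\partial^{-1}(cf_1-f_2).
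\]
The operator on the left has kernel spanned by $Q_c'$. So $\ker A$ is spanned by $\bQ_c'$, and every element of the range satisfies $\int(Q_c-Q_c'')(cf_1-f_2)=0$. We have $A\partial_c\bQ_c=-\bQ_c'$. For $(f_1,f_2)=\partial_c\bQ_c$ the last integral is $I'(c)>0$, where
\begin{equation}
I(c)=c\int(Q_c^2+Q_c'^2)=\tfrac{24}{5}\operatorname{sgn}(c)\,(c^2-1)^{3/2}(6c^2-1). \label{mom}
\end{equation}
Thus zero has algebraic multiplicity two.

An eigenfunction for a nonzero imaginary eigenvalue would decay at $+\infty$ and be bounded at $-\infty$. Lemma \ref{imag} and complex conjugation exclude this.

The operator $e^{A/c}$ is norm continuous in $c$, because $A/c-\partial_y$ is bounded and norm continuous. Its essential spectral radius is less than one. Its only spectrum on the unit circle is $1$, always of multiplicity two. So the number of eigenvalues outside the circle is locally constant in $c$, and by [11] it is zero. Both estimates follow.
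\end{proof}

\section{Rate of Convergence and Outgoing Velocities:}
\begin{lemma}\label{rate}
For every $N$-wave at $+\infty$ there are constants $x_j$ and $\delta>0$ such that
\[
\Big\|\bu(t)-\sum_j\bQ_{c_j}(\cdot-c_jt-x_j)\Big\|_X=O(e^{-\delta t}).
\]
The corresponding statement holds at $-\infty$.
\end{lemma}
\begin{proof}
The energy density $\mathsf e=\frac12(u^2+v^2+v_x^2)+\frac16u^3$ satisfies $\mathsf e_t=(vK(u+u^2/2))_x$. Since $u\ge-o(1)$, it is comparable to $u^2+v^2+v_x^2$ for large $t$.

Fix $1<s_1<\min|c_j|$ and put $\varphi(x)=(1+e^{\eta x})^{-1}$. For a line $x=x_0+st$ with $s\ge s_1$, let $J(t)=\int\varphi(x-x_0-st)\,\mathsf e\,dx$. Then
\[
J'=\int|\varphi'|\,\big(s\,\mathsf e+vK(u+u^2/2)\big)\,dx .
\]
On $L^2(|\varphi'|dx)$ the norm of $K$ is at most $(1-\eta^2)^{-1}$. Also $u^2\le o(1)|u|+C\sum_j Q_{c_j}(x-\xi_j)$. For small fixed $\eta$ and large $t$ it follows that
\begin{equation}
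-Ce^{-\eta d(t)}\le J'\le C\int|\varphi'|\,\mathsf e\,dx, \label{mono}
\end{equation}
where $d(t)$ is the distance from the line to the nearest $\xi_j(t)$.

Call a slope $s$ \emph{quiet} if $\bu$ is exponentially small in $X$ on some wedge $|x-st|<\varepsilon t$. Take $s_1<s<\min|c_j|$. The smoothed energy between the rays $x=\pm st$ tends to zero. By \eqref{mono} and its mirror image, its derivative is at least $-Ce^{-\delta t}$. So it is exponentially small, and $s_1$ is quiet.

Now let $s_0\ge s_1$ be quiet. Let $c_*$ be the next velocity above $s_0$, with position $\xi(t)$. Compare $J$ for the ray $x=s_0t$ with $J$ for the parallel line through $(\xi(t_0)-L,t_0)$. The difference tends to zero as $t\to\infty$. Integrating \eqref{mono} over $[t_0,\infty)$ gives
\[
\int_{s_0t_0}^{\xi(t_0)-L}\mathsf e(x,t_0)\,dx\le C\big(e^{-\eta L}+e^{-\delta t_0}\big),\qquad 0\le L\le\xi(t_0)-s_0t_0 .
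\]
Put $\mathbf w=\theta(x-s_0t)\bu$. For small $\alpha>0$, the function $\mathbf w(\xi+\cdot)$ is therefore bounded in $X_{-2\alpha}$. So it tends to $\bQ_{c_*}$ in $X_{-\alpha}$, a norm in which the faster waves are exponentially small. Since $s_0$ is quiet, the error made by the cutoff in \eqref{sys} is exponentially small in this norm too, if $\alpha$ is small enough.

By symmetry, Lemma \ref{semi} holds in $X_{-\alpha}$ backward in time. Let $A$ and its spectral projection $\Pi$ at zero refer to $c_*$. The implicit function theorem gives $C^1$ functions $\zeta=\xi+o(1)$ and $c=c_*+o(1)$ with
\[
\mathbf w(\zeta(t)+y,t)=\bQ_{c(t)}(y)+\be(y,t),\qquad \Pi\be=0 .
\]
With norms taken in $X_{-\alpha}$,
\[
\be_t=\frac{\dot\zeta}{c_*}A\be+(\dot\zeta-c)\bQ_c'-\dot c\,\partial_c\bQ_c+\mathbf g,\qquad
\|\mathbf g\|\le\big(o(1)+C|\dot\zeta-c|\big)\|\be\|+Ce^{-\delta t}.
\]
Applying $\Pi$ gives $|\dot\zeta-c|+|\dot c|\le o(1)\|\be\|+Ce^{-\delta t}$. Duhamel's formula from $+\infty$ then gives
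\[
\|\be(t)\|\le\int_t^\infty e^{-\varepsilon(t'-t)}\big(o(1)\|\be(t')\|+Ce^{-\delta t'}\big)\,dt' .
\]
Hence $\be$ decays exponentially, and $c$ and $\zeta-c_*t$ converge exponentially. This proves the desired estimate on $s_0t\le x\le(c_*+2\varepsilon)t$ for some small $\varepsilon$. In particular $c_*+\varepsilon$ is quiet, and we continue with the next wave.

To the right of a quiet ray beyond the last wave, the smoothed energy tends to zero and has an exponentially small derivative. So it is exponentially small. The half line $x<0$ follows by reflection.
\end{proof}

\begin{lemma}\label{same}
If a $2$-wave at $-\infty$ is an $N$-wave at $+\infty$, then $N=2$ and the velocities are unchanged.
\end{lemma}
\begin{proof}
The energy $\int\mathsf e$ and the momentum $-\int(uv+u_xv_x)$ are conserved. Denote their values on $\bQ_c$ by $E(c)$ and $I(c)$, and let $M(c)=\int Q_c=12|c|\sqrt{c^2-1}$. The sums of $E$ and of $I$ over the waves agree at $\pm\infty$.

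So do the sums of $M$. For a smooth bump $\varphi$ equal to $1$ near zero, $\int\varphi(x/T^3)u\,dx$ changes by $O(T^{-1/2})$ on $[-T,T]$. By Lemma \ref{rate}, its values at $\pm T$ converge to the two sums.

Put $\omega=c^3-c$. From \eqref{mom} and the profile equation, $dI=6\omega\,dM$ and $dE=c\,dI$. Let $n^\pm(c)$ count the waves at $\pm\infty$ that move in the direction of $c$ with speed above $|c|$. Then $d=n^+-n^-$ is orthogonal to $1$, $\omega$ and $c\omega$ for the measure $|dM|$ on $|c|>1$. Moreover $c\omega$ is a strictly convex function of $\omega$, because its slope $(4c^3-2c)/(3c^2-1)$ increases on this set.

If the incoming waves move in the same direction, then $d\le0$ between any two points where $d<0$, since $n^+\le1\le n^-$ there. If they move in opposite directions, then $d(c)<0$ forces $n^+=0$ from $c$ outward. In that case $d\ge0$ between any two points where $d>0$.

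In either case take the smallest interval containing the points in question, and subtract from $c\omega$ its chord, as a function of $\omega$, over that interval. The product of the result with $d$ has one sign and integral zero. So $d=0$ almost everywhere. If there are no such points, $\int d\,|dM|=0$ gives the same conclusion.
\end{proof}

\section{Construction of the Two-Wave Solution:}
After a reflection we may assume that $c_1>1$ and that either
\[
1<c_2<c_1\quad(\text{overtaking},\ \kappa_2<\kappa_1)\qquad\text{or}\qquad c_2\le-c_1\quad(\text{head-on},\ \kappa_2\ge\kappa_1).
\]
Put $\Delta=c_1-c_2$, $y=x-c_1t$ and $z=c_2t-x$. Then $y+z=-\Delta t$, and $y,z>0$ between the incoming waves.

By \eqref{Om} we can fix $0<2\delta_0\le\min\kappa_j$ with the following property. If $\re\lambda\ge\Delta\min\kappa_j$, all roots of $D$, for either wave, satisfy $|\re\mu|\ge2\delta_0$.

\emph{Exponents.} Let $\Lambda_1\ni0,\kappa_1$ and $\Lambda_2\ni0,\kappa_2$ be the smallest sets closed under addition and the following two rules.
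\begin{itemize}
\item If $0\ne q\in\Lambda_2$, and $\mu$ is a root for wave 1 at $\lambda=\Delta q$ with $\re\mu<0$, then $q-\mu\in\Lambda_1$.
\item If $0\ne p\in\Lambda_1$, and $\mu$ is a root for wave 2 at $\lambda=\Delta p$ with $\re\mu>0$, then $p+\mu\in\Lambda_2$.
\end{itemize}
Each step raises the real part by at least $2\delta_0$. So only finitely many elements have real part below any given bound. The position of the roots gives three further facts.
\begin{enumerate}
\item[(E1)] Every nonzero $p\in\Lambda_1$ has $\re p\ge\kappa_1$.
\item[(E2)] Every $q\in\Lambda_2$ other than $0$ and $\kappa_2$ has $\re q>\kappa_2$.
\item[(E3)] In the head-on case both sets are real, since each rule involves a single root.
\end{enumerate}

\emph{Formal solutions.} We use \eqref{sys} in the local form $u_t=v_x$, $v_t-v_{xxt}=(u+u^2/2)_x$. We construct two formal solutions
\[
S_1=\sum_{q\in\Lambda_2}e^{-qz}\mathbf V^1_q(y,z),\qquad S_2=\sum_{p\in\Lambda_1}e^{-py}\mathbf V^2_p(y,z),
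\]
with $\mathbf V^1_0=\bQ_{c_1}(y)$ and $\mathbf V^2_0=\bQ_{c_2}(z)$. Here $\mathbf V_q^1$ is a polynomial in $z$ and $\mathbf V^2_p$ is a polynomial in $y$. We require two properties, with all expansions valid also for derivatives.
\begin{enumerate}
\item[(i)] For common polynomials $\boldsymbol\pi_{pq}(y,z)$, we have $\mathbf V^1_q\sim\sum_pe^{-py}\boldsymbol\pi_{pq}$ as $y\to+\infty$ and $\mathbf V^2_p\sim\sum_qe^{-qz}\boldsymbol\pi_{pq}$ as $z\to+\infty$.
\item[(ii)] Write $e^{-qz}\mathbf V^1_q=e^{\Delta qt}\mathbf w_q(y,t)$, with $\mathbf w_q$ polynomial in $t$. As $y\to-\infty$, its coefficients expand in terms $y^je^{\mu y}$ with $\re\mu\ge2\delta_0$. The same holds for $S_2$ as $z\to-\infty$.
\end{enumerate}

Suppose the terms with $\re p,\re q<\rho$ are known, and let $\re q=\rho>0$. The equation for $\mathbf w_q$ is the linearization at wave 1, with a source made of earlier terms. The $\boldsymbol\pi_{pq}$ with $\re p<\rho$ are already known from $S_2$, and they satisfy the $e^{-py-qz}$ components of the system. Subtract
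\[
\theta(y)\sum_{\re p<\rho}e^{(q-p)y}\boldsymbol\pi_{pq}
\]
from $\mathbf w_q$. The remaining source is then polynomially bounded in $y$.

By Lemma \ref{semi} and the position of the roots, the equation $(\Delta q-A)\mathbf w=0$ has an exponential dichotomy on $\mathbb R$. Solving from the top power of $t$ downward gives a unique polynomially bounded solution. By variation of constants it has expansions at both ends. Their exponents come from the source and from the decaying roots, shifted by multiples of $\kappa_1$. They are thus of the kinds allowed in (i) and (ii).

The terms of $S_2$ are found in the same way. When $\re p=\re q=\rho$, the two constructions give the same $\boldsymbol\pi_{pq}$. Both solve the same constant coefficient equation, whose symbol is invertible because the $x$-exponent is imaginary and the $t$-exponent is not. This completes the induction.

\emph{Existence.} Truncate both series at real part $n$ and put
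\[
\mathbf U_n=\theta(z-y)S_1^{\le n}+\big(1-\theta(z-y)\big)S_2^{\le n}.
\]
As $t\to-\infty$, this is exponentially close in $Y$ to $\mathbf R=\bQ_{c_1}(y)+\bQ_{c_2}(z)$. We have $z\ge\Delta|t|/2$ on the support of the first piece, and $y\ge(\Delta|t|-1)/2$ on that of the second. By (i) and (ii), for every $\gamma$ and all large $n$, the residual of $\mathbf U_n$ is $O(e^{-\gamma|t|})$ in the norm $\|\cosh(\delta_0x)\,\cdot\,\|_Y$, and so are its derivatives.

For $t$ near $-\infty$, the Lipschitz constant of $\cF$ near $\mathbf U_n$ in this norm is bounded independently of $n$. For $\gamma$ above this bound, the equation
\[
\mathbf d(t)=\int_{-\infty}^t\big[\cF(\mathbf U_n+\mathbf d)-\partial_t\mathbf U_n\big]\,dt'
\]
is solved by contraction. We obtain a solution $\bu=\mathbf U_n+\mathbf d$ with
\begin{equation}
\|\cosh(\delta_0x)(\bu-\mathbf U_n)\|_Y=O(e^{-\gamma|t|})\qquad(t\to-\infty). \label{app}
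\end{equation}

\emph{Uniqueness.} Let $G(t,t')$ be the propagator of $\mathbf d_t=\cF'(\mathbf R)\mathbf d$ on $X$. Fix $T$ and split the data at time $t'$ with the cutoff $\theta(z-y)$. On $[t',t'+T]$ each piece follows the linearized flow of one wave, with an error that tends to zero in operator norm as $t'\to-\infty$. This is because that flow is bounded in exponentially weighted norms and the other wave is far away.

By Lemma \ref{semi}, $\|G(t'+T,t')\|\le C_\varepsilon e^{\varepsilon T}+o(1)$. Taking $T$ large and iterating gives $\|G(t,t')\|\le Ce^{2\varepsilon(t-t')}$ for $t'\le t$ near $-\infty$.

Now take two $2$-waves at $-\infty$ with velocities $c_1,c_2$. By Lemma \ref{rate}, after translations both are $\mathbf R+O(e^{-\delta|t|})$ in $X$. Their difference $\mathbf d$ solves the linear equation above, perturbed by an operator of norm $o(1)$. So
\[
\|\mathbf d(t)\|_X\le Ce^{3\varepsilon(t-t')}e^{-\delta|t'|}.
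\]
Choose $3\varepsilon<\delta$ and let $t'\to-\infty$. Then $\mathbf d=0$. This proves part (a), and shows that $\bu$ in \eqref{app} does not depend on $n$.

\section{Inelasticity of the Collision:}
Suppose that part (b) is false. Then $\bu$ is global. By Lemma \ref{same} and part (a), $\bu(x,t)=\bu(x_0-x,t_0-t)$ for some $x_0,t_0$. Let $U_n^-$ be the first component of $\mathbf U_n$, and let $U_n^+(x,t)=U_n^-(x_0-x,t_0-t)$.

As $x\to-\infty$, the functions $U^\pm_n$ expand in terms $\pi(x,t)e^{\mu x+\omega t}$ with polynomial $\pi$. Letting $n\to\infty$ gives two formal series $\Sigma^\pm$. The series $\Sigma^-$ comes from $S_1$, and $\Sigma^+$ from the reflection of $S_2$. Hence the terms of $\Sigma^+$ satisfy
\begin{equation}
\omega+c_2\mu=-\Delta p\ \text{ for some }p\in\Lambda_1,\qquad \pi\text{ is constant if }p=0. \label{fut}
\end{equation}

\begin{lemma}\label{match}
$\Sigma^+=\Sigma^-$.
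\end{lemma}
\begin{proof}
Put $U_n=\theta(t)U_n^++(1-\theta(t))U_n^-$, $d_n=u-U_n$ and $\mathcal D=(1-\partial_x^2)\partial_t^2-\partial_x^2$. Then
\begin{equation}
\mathcal Dd_n=g_n:=\partial_x^2\big[(U_n+\tfrac12d_n)d_n\big]-R_n,\qquad R_n=\mathcal DU_n-\tfrac12\partial_x^2U_n^2 . \label{dn}
\end{equation}
Write $f\in\mathcal E(\beta,\gamma)$ if
\[
f=\theta(-x)\sum a_{\mu j}(t)x^je^{\mu x}+f_0,\qquad |a_{\mu j}(t)|+\|(1+e^{-\beta x})f_0\|_{H^1}\le Ce^{-\gamma|t|}\quad(t\in\mathbb R),
\]
where the sum is finite and $2\delta_0\le\re\mu<\beta$. We always choose $\beta$ different from $1$ and from the countably many real parts of sums of exponents in $\Sigma^\pm$.

By (ii), $U_n\in\mathcal E(\beta,-C_\beta)$ with $C_\beta$ independent of $n$. Also $R_n\in\mathcal E(\beta,\gamma)$ for every $\gamma$ once $n$ is large. Indeed, passing from a weight in $y$ or $z$ to a weight in $x$ costs only a factor $e^{C\beta|t|}$. We claim that
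\begin{equation}
\text{for all }\beta,\gamma\text{ and all large }n,\qquad d_n\in\mathcal E(\beta,\gamma). \label{claim}
\end{equation}
For $\beta=\delta_0$ this follows from \eqref{app}, its reflection, and Gronwall's inequality on bounded time intervals.

Assume the claim for one $\beta\ge\delta_0$ and all $\gamma$, and take $\beta'\in(\beta+\delta_0/2,\beta+\delta_0)$. The product in \eqref{dn} then lies in $\mathcal E(\beta',\gamma)$ for every $\gamma$ and large $n$. So the Laplace transform $\hat g_n(\mu,t)$ in $x$ continues to $0<\re\mu<\beta'$, with finitely many poles.

For imaginary $\mu$, the function $\hat d_n$ decays as $t\to-\infty$ and also as $t\to+\infty$. Hence, for \emph{both} signs,
\begin{equation}
\hat d_n(\mu,t)=\int_{\pm\infty}^t\frac{\sinh\big(\Omega(\mu)(t-t')\big)}{\Omega(\mu)}\,\frac{\hat g_n(\mu,t')}{1-\mu^2}\,dt' . \label{duh}
\end{equation}
The kernel depends only on $\Omega^2=\mu^2/(1-\mu^2)$. If $\beta'>1$, remove from the strip a small disc $B_1$ around $\mu=1$. Take $\gamma$ larger than $\sup|\Omega|$ on what remains. Both integrals continue meromorphically to this connected set, and so they agree on it. Using $-\infty$ for $t<0$ and $+\infty$ for $t>0$, we see that $\hat d_n$ obeys the same bounds there as $\hat g_n/(1-\mu^2)$, including the factor $e^{-\gamma|t|}$.

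It remains to exclude an essential singularity in $B_1$. Multiply $\hat g_n$ and $\hat d_n$ by a polynomial in $\mu$ that cancels the poles of $\hat g_n$. Let $\tilde g,\tilde d$ be the Fourier transforms in $t$ of the products, at real frequency $\nu$. Outside $B_1$,
\[
\big(\nu^2(\mu^2-1)-\mu^2\big)\,\tilde d(\mu,\nu)=\tilde g(\mu,\nu).
\]
In $\re\mu>0$ the factor on the left vanishes only when $|\nu|>1$, at the simple zero $\mu(\nu)=|\nu|/\sqrt{\nu^2-1}$. The function $\tilde g(\mu(\nu),\nu)$ is real analytic on each of the two half lines where $\mu(\nu)<\beta'$. It vanishes when $\mu(\nu)$ lies outside $B_1$, and hence identically.

So $\tilde d(\cdot,\nu)$ extends holomorphically to $B_1$ for every $\nu$. That is, $\oint_{\partial B_1}(\mu-1)^j\tilde d\,d\mu=0$ for all $j\ge0$. By Fourier inversion, the same polynomial multiple of $\hat d_n(\cdot,t)$ extends holomorphically to $B_1$. It is $O(e^{-\gamma|t|})$ there by the maximum principle. Moving the inversion contour to $\re\mu=\beta'$ gives $d_n\in\mathcal E(\beta',\gamma)$. This proves \eqref{claim}.

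Thus $u\sim\sum a_{\mu j}(t)x^je^{\mu x}$ as $x\to-\infty$, to all orders. Substitute this in the equation, in the sense of distributions in $t$. Then $(1-\mu^2)a_{\mu j}''-\mu^2a_{\mu j}$ is expressed through coefficients with the same $\mu$ and larger $j$, and products of coefficients with smaller $\re\mu$. By induction each $a_{\mu j}$ is an exponential polynomial in $t$.

By \eqref{claim}, $a_{\mu j}$ differs from the corresponding coefficient of $U_n^\pm$ by $O(e^{-\gamma|t|})$ as $t\to\pm\infty$, with $\gamma$ arbitrarily large. So $\Sigma^+$ and $\Sigma^-$ both equal the expansion of $u$.
\end{proof}

\begin{proof}[Proof of part (b)]
Take the term $q=\kappa_2$ of $S_1$ and put $\lambda=\Delta\kappa_2$. By (E2) this term solves the homogeneous linearized system. It is not zero, because $\boldsymbol\pi_{0\kappa_2}$ is the nonzero constant in the tail of $\bQ_{c_2}$. Let $w(y)$ be the first component of the leading coefficient in $t$ of $\mathbf w_{\kappa_2}$. Then $w$ is a nonzero solution of \eqref{lin} for $c=c_1$, and it decays at $-\infty$.

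By (i), the terms $y^je^{\mu y}$ of $w$ at $+\infty$ have $\mu=\kappa_2-p$ with $p\in\Lambda_1$. A term at $-\infty$ gives a term of $\Sigma^-$ with $\omega=\lambda-c_1\mu$. By Lemma \ref{match} and \eqref{fut}, it has $\mu=\kappa_2+p$ with $p\in\Lambda_1$. At both ends $j=0$ if $p=0$.

\emph{Overtaking case.} Here $\lambda=c_1\kappa_2-\Omega(\kappa_2)$. The function $c_1\mu-\Omega(\mu)$ is strictly concave on $(0,1)$ and vanishes at $0$ and $\kappa_1$. It therefore takes the value $\lambda$ twice in $(0,\kappa_1)$, counting multiplicity. The function $c_1\mu+\Omega(\mu)$ takes this value once there. So all three roots with positive real part lie in $(0,\kappa_1)$, and $\kappa_2$ is one of them. By (E1), such a root can equal $\kappa_2\pm p$ only if $p=0$.

\emph{Head-on case.} Here $\lambda=c_1\kappa_2+\Omega(\kappa_2)$. On $(0,1)$ we have $c_1\mu-\Omega(\mu)<c_1\kappa_1<\lambda$, and $D>0$ on $[1,\infty)$. So $\kappa_2$ is the only positive root, and it is simple. The other two roots with positive real part form a nonreal conjugate pair. By (E3) they do not occur in the expansions of $w$.

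In both cases Lemma \ref{scat} applies with $\mu_0=\kappa_2$ and gives $w=0$. This contradiction proves the theorem.
\end{proof}

\section{Conclusion:}
No collision of two solitary waves of the MEE rod equation is elastic, whatever their directions and amplitudes. The constants $v_0$ and $m$ scale out, so the result holds for every rod material listed in [3]. The scaling symmetry $1+u\mapsto s^2(1+u)(x,st)$ carries it over to the waves of [3] on a constant background $u_1>-1$. The non-integrability suggested there is thus proved as a property of real solutions, and Lemma \ref{scat} traces it to the failure of the Painlev\'e test.

The proof does not measure the size of the residue, and it does not decide whether the solution exists for all later times. Collisions of three or more waves are not treated.

\section{References:}
\noindent
[1] Weiss J., Tabor M., Carnevale G.: The Painlev\'e property for partial differential equations. J. Math. Phys. 24, 522--526 (1983).\\
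{[2]} Xue C.X., Pan E., Zhang S.Y.: Solitary waves in a magneto-electro-elastic circular rod. Smart Mater. Struct. 20, 105010 (2011).\\
{[3]} Ghosh A., Maitra S., Roy Chowdhury A.: Exact solutions and symmetry analysis of a Boussinesq type equation for longitudinal waves through a magneto-electro-elastic circular rod. arXiv:2010.00797.\\
{[4]} Bogolubsky I.L.: Some examples of inelastic soliton interaction. Comput. Phys. Commun. 13, 149--155 (1977).\\
{[5]} Clarkson P.A., LeVeque R.J., Saxton R.: Solitary-wave interactions in elastic rods. Stud. Appl. Math. 75, 95--122 (1986).\\
{[6]} Martel Y., Merle F., Mizumachi T.: Description of the inelastic collision of two solitary waves for the BBM equation. arXiv:0803.4020.\\
{[7]} Martel Y., Merle F.: Inelastic interaction of nearly equal solitons for the BBM equation. arXiv:0911.0932.\\
{[8]} Martel Y., Merle F.: On the nonexistence of pure multi-solitons for the quartic gKdV equation. arXiv:1409.7876.\\
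{[9]} Liu B., Yang B.: Nonexistence of pure 2-solitons for the quartic generalized Korteweg--de Vries equation. arXiv:2612.50125.\\
{[10]} Martel Y.: Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations. Amer. J. Math. 127, 1103--1140 (2005).\\
{[11]} Pego R.L., Weinstein M.I.: Convective linear stability of solitary waves for Boussinesq equations. Stud. Appl. Math. 99, 311--375 (1997).\\
{[12]} Maul\'en C., Mu\~noz C.: Decay in the one dimensional generalized Improved Boussinesq equation. arXiv:1904.10129.
\end{document}
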